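# Isospectral rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when two non-Lattès rational maps have the same multiplier spectrum. Either they are related by elementary transformations, or, up to such transformations, they form one of three kinds of Sunada pair. Inequivalent pairs occur in degree 7, so the conjecture of Pakovich and Ji–Xie is false in general. We prove it for polynomials and in every even degree. We also prove the Ji–Xie conjecture that the length spectrum determines a general rational map up to complex conjugation. The main step shows that non-exceptional maps which are not intertwined share only subexponentially many multipliers.

## 1. Introduction

Let $f\in\mathbb C(z)$ have degree $d\ge2$. Juxtaposition of maps denotes composition, and $f^n$ is the $n$-th iterate. Let $S_n(f)$ be the multiset of multipliers of the $d^n+1$ fixed points of $f^n$, and let $L_n(f)$ be the multiset of their moduli. The sequences $(S_n(f))_n$ and $(L_n(f))_n$ are the *multiplier spectrum* and the *length spectrum*. Maps with the same multiplier spectrum are *isospectral*.

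A map is *exceptional* if it is a Lattès map or is conjugate to $z^{\pm d}$ or to $\pm$ a Chebyshev polynomial. *Equivalence*, written $f\sim g$, is the relation generated by the elementary transformations $UV\mapsto VU$. It includes conjugacy. A *periodic curve* for $(f,g)$ is an irreducible curve in $\mathbb P^1\times\mathbb P^1$, neither vertical nor horizontal, that is periodic under $f\times g$. If one exists, $f$ and $g$ are *intertwined*. We write $M_d$ for the moduli space of maps of degree $d$, and $\bar g$ for the complex conjugate of $g$.

### Previous results

McMullen [Mc] proved that, outside the flexible Lattès family, the multiplier spectrum determines a map up to finitely many conjugacy classes. He asked whether it determines the map uniquely. Lattès maps and equivalent maps show that it does not. Pakovich asked whether these are the only obstructions, and Ji and Xie conjectured that they are [JX2, Conjecture 1.7].

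Ji and Xie proved that the multiplier spectrum is generically injective [JX2]. Periods one and two suffice generically, by Huguin [H2] for polynomials and G.-R. Zhang [Zh2] for rational maps. For polynomials, Zhang [Zh1] showed that isospectral pairs are intertwined apart from isolated exceptions.

For the length spectrum, Ji and Xie proved the analogue of McMullen's finiteness theorem [JX1]. They conjectured that it is generically injective up to complex conjugation [JX2, Conjecture 1.9]. They also conjectured that, for non-Lattès maps, it determines the multiplier spectrum up to complex conjugation [JX2, Conjecture 1.10].

Our starting point is a theorem of Ji, Xie and Zhang [JXZ2]. If $f,g$ are polynomials of equal degree over $\overline{\mathbb Q}$ with disconnected Julia sets and equal Lyapunov exponents, then $f$ is intertwined with $g$ or $\bar g$. This applies in particular when the length spectra agree. For the Lyapunov exponent alone, the hypotheses on the coefficients and the Julia sets are necessary. For the spectra, we remove both and treat all rational maps.

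### New results

**Theorem A.** *Let $f,g\in\mathbb C(z)$ have degree $d\geq 2$, with $f$ non-exceptional. Count intersections of multisets with multiplicity.*

1. *If $f$ and $g$ are not intertwined, then $|S_n(f)\cap S_n(g)|\le e^{o(n)}$.*
2. *If $f$ is intertwined with neither $g$ nor $\bar g$, then $|L_n(f)\cap L_n(g)|\le e^{o(n)}$.*

A rational map $B$ *normalizes* a finite Möbius group $H$ if $Bh=\alpha(h)B$ for all $h\in H$, where $\alpha$ is an automorphism of $H$. It then induces a map $B/H$ of $\mathbb P^1/H\cong\mathbb P^1$.

**Definition.** A *Sunada pair* is a pair of one of the following types.

- **Type I.** Put $\iota(z)=-z$, $\tau(z)=1/z$ and $H=\langle\tau\rangle$. The map $B$ commutes with $\iota$ and $\tau$, and satisfies $B\sim\iota B$, $\tau B\sim\iota\tau B$ and $B'(1)=0$. The pair is $(B/H,\ \iota B/H)$.
- **Type II.** The map $B$ commutes with every element of an icosahedral group $I\cong A_5$. Let $H\subset I$ be a Klein four-group, normalized by $\omega\in I$ of order 3. The pair is $(\omega B/H,\ \omega^{-1}B/H)$.
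- **Type III.** The map $B$ normalizes an icosahedral group $I$, inducing an outer automorphism. It also normalizes a subgroup $H\subset I$ of order 5. Let $\tau\in I$ be an involution normalizing $H$. The pair is $(B/H,\ \tau B/H)$.

**Theorem B.** *Let $f,g\in\mathbb C(z)$ have degree $d\geq2$, with $f$ not Lattès. Then $f$ and $g$ are isospectral if and only if either $f\sim g$, or $f\sim f_0$ and $g\sim g_0$ for a Sunada pair $(f_0,g_0)$.*

*In particular, isospectrality implies $f^2\sim g^2$ or $f^3\sim g^3$. If $d$ is even or $f$ is a polynomial, it implies $f\sim g$.*

For example, the maps
$$f(w)=w^2\left(\frac{w-7}{7w+1}\right)^5\qquad\text{and}\qquad g(w)=-\frac1{f(w)}\tag{1.1}$$
are isospectral, inequivalent and not Lattès. This disproves Conjecture 1.7 of [JX2].

**Theorem C.** *Let $f,g\in\mathbb C(z)$ have degree $d\geq2$ and the same length spectrum.*

1. *If $f$ lies outside a certain proper Zariski closed subset of $M_d$, defined over $\mathbb Q$, then $f$ is conjugate to $g$ or $\bar g$.*
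2. *If $f$ is a polynomial, or a non-Lattès map of even degree, then $f\sim g$ or $f\sim\bar g$.*

Part 1 is Conjecture 1.9 of [JX2]. Part 2 proves Conjecture 1.10 in the stated cases. Example 5.5 disproves it in degree 11. We do not classify isospectral Lattès maps.

### Method

Suppose periodic points $x$ of $f$ and $y$ of $g$ have the same multiplier $\lambda$. We compute the correlation of $\log|\lambda|$ with a test function $\varphi(x)$ over the Galois orbit of $(x,y)$. Computed from $f$, it is nonzero by a theorem of Zdunik. Computed from $g$, it is a sum of $n$ terms. A Bézout argument shows that boundedly many terms carry almost all of this sum, and these terms come from periodic curves. This gives Theorem A. Isospectrality then becomes a Gassmann condition, as in Sunada's construction [S], in an extension of $\mathbb Z$ by a finite Möbius group.

Galois equidistribution was applied to multipliers by Huguin [H1], and together with dynamical Manin–Mumford by Ji, Xie and Zhang [JXZ1].

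### Quoted results

Besides classical facts, the proofs use the following published results.

**(Q1)** [Mi2] Exceptional maps form a constructible subset of $M_d$ of dimension at most one. A map is exceptional if and only if an iterate is. If $fX=XB$ with $X,B$ nonconstant rational maps, then $f$ is exceptional if and only if $B$ is. If instead $B$ acts on a curve of genus one, then $f$ is Lattès.

Consequently, let $f$ be non-exceptional and let $C$ be a periodic curve for $(f,g)$ of period $p$. By Riemann–Hurwitz, its normalization is a map $(\pi_1,\pi_2):\mathbb P^1\to C$, and for some rational map $B$,
$$f^p\pi_1=\pi_1B,\qquad g^p\pi_2=\pi_2B.\tag{1.2}$$
In particular $g$ is non-exceptional.

**(Q2)** [P1, Mc] Equivalent maps are isospectral. Hence the equivalence class of a non-exceptional map contains a number of conjugacy classes bounded in terms of $d$.

**(Q3)** [L, DS, Mi1] The maximal entropy measure $\mu_f$ is mixing and gives mass $O(r^\alpha)$ to discs of radius $r$, for some $\alpha>0$. The fixed points of $f^n$ equidistribute to it. If $fX=XB$, then $X_*\mu_B=\mu_f$. Only finitely many periodic points are non-repelling, and their multiplicities as fixed points of $f^n$ are bounded independently of $n$.

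**(Q4)** [Zd], with [PUZ]. Let $\|f'\|$ be the spherical derivative and put $\ell=\log\|f'\|-\int\log\|f'\|\,d\mu_f$. If $f$ is non-exceptional, then
$$\int\ell^2\,d\mu_f+2\sum_{k\ge1}\int\ell\cdot(\ell\circ f^k)\,d\mu_f>0.$$

**(Q5)** [GNY, Theorem 1.1] Suppose $\deg f=\deg g$ and $f$ is non-exceptional. An irreducible curve, neither vertical nor horizontal, with infinitely many preperiodic points of $f\times g$ is preperiodic. If it has infinitely many periodic points, it is therefore periodic.

**(Q6)** [P2, Theorem 1.2] If $B$ is non-exceptional, there are finitely many maps $X_j$ such that every nonconstant rational map commuting with $B$ has the form $X_jB^k$ with $k\geq0$.

## 2. Equidistribution off a curve of controlled degree

In §§2–3, the maps $f,g$ have degree $d$ and are defined over a number field $K\subset\mathbb C$ containing $\sqrt{-1}$. For an algebraic point $z$, let $\deg z=[K(z):K]$, and let $\langle\psi\rangle_z$ be the average of $\psi$ over the Galois orbit of $z$ over $K$.

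We use the chordal distance $[x,x']=|x\wedge x'|/(|x||x'|)$ on $\mathbb P^1$ and the Euclidean product distance on $\mathbb P^1\times\mathbb P^1$. The norm $\|\psi\|_{\rm Lip}$ is the sup norm plus the Lipschitz constant. A curve has *degree at most $D$* if both entries of its bidegree are at most $D$.

The next lemma is a version, for product maps, of a theorem of Yap [Y]. See [FRL] for dimension one. We give a direct proof using a basis of the kind introduced by Baker [B].

**Lemma 2.1.** *Let $\psi$ be a real Lipschitz function on $\mathbb P^1\times\mathbb P^1$ and let $0<\eta\le1$. There is a curve $Z$ over $K$, of degree $O_{f,g,K}(\eta^{-4})$, such that every periodic point $z\notin Z$ of $f\times g$ satisfies*
$$\Big|\langle\psi\rangle_z-\int\psi\,d(\mu_f\otimes\mu_g)\Big|\le\eta\|\psi\|_{\rm Lip}.$$

*Proof.* We may assume that $0\le\psi\le1$ and that $\psi$ is 1-Lipschitz. For $r\ge1$ put $k=d^r$, $t=k^{1/3}$, $s=\lceil t^2\rceil$ and $N=k+s$.

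*A basis.* Let $(P_j,Q_j)$ be the $j$-th iterate of a homogeneous lift of $f$ over $K$. Consider the $k$ forms of degree $k-1$
$$e_a=\prod_{j=0}^{r-1}P_j^{a_j}Q_j^{d-1-a_j},\qquad 0\le a_j<d.$$
They are linearly independent, because the functions $\prod_j f^j(z)^{a_j}$ are a basis of $\mathbb C(z)$ over $\mathbb C(f^r)$. Define $e'_b$ in the same way from $g$. For a form $P$ of bidegree $(k-1,k-1)$ and a place $v$, put
$$\|P(x,y)\|_v=\frac{|P(x,y)|_v}{\max_{a,b}|e_a(x)e'_b(y)|_v}.$$
We omit $v$ for the given embedding in $\mathbb C$.

Suppose $P=\sum c_{ab}e_ae'_b$ with $c_{ab}\in\mathcal O_K$, and that the $c_{ab}$ are $O(1)$ at all the other infinite places of $K$. Periodic points have bounded Weil height $h$. So for periodic $z=(x,y)$, the projective point $(e_a(x)e'_b(y))_{a,b}$ has height
$$(d-1)\sum_{j<r}\big(h(f^jx)+h(g^jy)\big)=O(\log k).$$
We have $\|P\|_v\le1$ at finite places and $\|P\|_v\ll k^2$ at the other infinite places. If $P(z)\ne0$, the product formula therefore gives
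$$\langle\log\|P\|\rangle_z\ge-O(\log k).\tag{2.1}$$

*A sampling grid.* Norm forms $Q$ of degree $N-1$ on $\mathbb P^1$ by $|Q(x)|/(|x|^s\max_a|e_a(x)|)$. Choose $N$ points maximizing the Vandermonde determinant in this norm. By Cramer's rule, the associated Lagrange forms have norm at most 1 everywhere. Do the same for $g$, and let $G$ be the product of the two sets.

Interpolate $P(x,y)\,(x\cdot\bar x_0)^s(y\cdot\bar y_0)^s$ on $G$, where $x_0,y_0$ are unit vectors. Since $|x\cdot\bar x_0|/|x|\le e^{-[x,x_0]^2/2}$, we get for every $z_0=(x_0,y_0)$
$$\|P(z_0)\|\le N^2\max_{z\in G}\|P(z)\|\,e^{-s\,{\rm dist}(z,z_0)^2/2}.\tag{2.2}$$

*An auxiliary form.* Let $\bar\psi$ be the mean of $\psi$ on $G$. By the counting form of Minkowski's theorem, for $R\ge1$ there are at least $R^2$ elements $c\in\mathcal O_K$ with $|c|\ll R$ that are $O(1)$ at the other infinite places. They give at least $R^{2k^2}$ forms $P$.

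The normalized value of such a form at $z\in G$ lies in a disc of radius $O(k^2R)$. Cut this disc into $O(e^{2t\psi(z)})$ pieces of diameter at most $k^2Re^{-t\psi(z)}$. There are more forms than choices of pieces for a suitable $R$ with
$$\log R=(N/k)^2\,t\bar\psi+O(1)=t\bar\psi+O(1).$$
The difference of two forms then gives $P\ne0$ with $\|P(z)\|\le k^2Re^{-t\psi(z)}$ on $G$. Since $t\delta-s\delta^2/2\le1/2$ for all $\delta$, (2.2) yields
$$\log\|P\|\le t(\bar\psi-\psi)+O(\log k)$$
everywhere. By (2.1), $\langle\psi\rangle_z\le\bar\psi+O(k^{-1/4})$ at periodic points with $P(z)\ne0$.

Apply the same argument to $1-\psi$. We obtain $|\langle\psi\rangle_z-\bar\psi|\ll k^{-1/4}$ off a curve over $K$ of degree at most $2k$. Now average this estimate over the fixed points of $f^n\times g^n$ and let $n\to\infty$. The proportion on the curve tends to zero, so (Q3) gives $|\bar\psi-\int\psi\,d(\mu_f\otimes\mu_g)|\ll k^{-1/4}$. Take $k\asymp\eta^{-4}$. ∎

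**Corollary 2.2.** *For a periodic point $x$ of $f$ and a Lipschitz function $\psi$ on $\mathbb P^1$,*
$$\Big|\langle\psi\rangle_x-\int\psi\,d\mu_f\Big|\ll\|\psi\|_{\rm Lip}(\deg x)^{-1/4}.$$
*For $D\ge2$, the number of periodic points of degree at most $D$ is at most $D^{O(1)}$.*

*Proof.* Apply the lemma to $(x,y)\mapsto\psi(x)$. Each periodic $x$ with error greater than $\eta\|\psi\|_{\rm Lip}$ gives a vertical component of $Z$. These points therefore form a Galois-stable set of size $O(\eta^{-4})$. This proves the first assertion.

For the second, choose $r=D^{-O(1)}$ so that any $D$ discs of radius $3r$ have total mass at most $1/2$. Cover the sphere by $O(r^{-2})$ discs of radius $r$. For each centre $p$ put $\psi_p=\max(0,2r-[\,\cdot\,,p])$.

If $\deg x\le D$, one of these discs has mass $\gg r^2$ and has its centre $p$ at distance at least $2r$ from every conjugate of $x$. Then $\langle\psi_p\rangle_x=0$, while $\int\psi_p\,d\mu_f\gg r^3$. Thus $x$ lies in one of $O(r^{-2})$ sets of size $O(r^{-12})$. ∎

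## 3. Equal multipliers force a periodic curve

In this section $f$ is non-exceptional.

**Lemma 3.1.** *There is a real Lipschitz function $\varphi$ with $\int\varphi\,d\mu_f=0$ for which*
$$\beta=\lim_{R\to\infty}\int(\varphi\circ f^R)\,\log\|(f^{2R})'\|\,d\mu_f$$
*exists and is nonzero.*

*Proof.* The operator $\Lambda=d^{-1}f_*$ is the adjoint of composition with $f$ on $L^2(\mu_f)$. For $\varphi$ of mean zero, the integral equals
$$\sum_{k=0}^{R-1}\int\Lambda^k\varphi\cdot\ell\,d\mu_f+\sum_{k=1}^{R}\int\varphi\cdot\Lambda^k\ell\,d\mu_f.$$

We recall a standard estimate [DS]. Let $\psi$ have mean zero and be a difference of quasi-subharmonic functions. Write $|\Delta\psi|$ for the total variation of its Laplacian. The kernels $\log[\,\cdot\,,x]$ are bounded in $L^2(\mu_f)$ by (Q3), so $\|\psi\|_{L^2}\ll|\Delta\psi|$. Also $|\Delta\Lambda\psi|\le|\Delta\psi|/d$. Hence $\|\Lambda^k\psi\|_{L^2}\ll d^{-k}|\Delta\psi|$.

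Let $\varphi_t$ be $\max(\ell,-t)$ minus its mean. These functions are Lipschitz, have uniformly bounded $|\Delta\varphi_t|$, and converge to $\ell$ in $L^2$. So $\beta(\varphi_t)$ exists. By dominated convergence it tends to the positive number in (Q4). Take $t$ large. ∎

Fix this $\varphi$. Let $n$ run through an infinite set of positive integers. A sequence $(y_n)$ is *large* for $g$ if $g^n(y_n)=y_n$ and $\deg y_n\ge e^{\varepsilon n}$ for some fixed $\varepsilon>0$. We write $\lambda_n(y)$ for the multiplier of the relevant $n$-th iterate at a fixed point $y$.

**Proposition 3.2.** *Let $(x_n)$ and $(y_n)$ be large for $f$ and $g$. Along a subsequence,*
$$\big\langle\varphi(x)\log|\lambda_n(y)|\big\rangle_{(x_n,y_n)}\longrightarrow q\beta$$
*for an integer $q\ge0$. If $q\ge1$, then along this subsequence some point $(x_n,g^{j_n}y_n)$ lies on a fixed periodic curve over $\overline{\mathbb Q}$. If $g=f$ and $y_n=x_n$, then $q\ge1$.*

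*Proof.* Choose $\varepsilon$ valid for both sequences, and take $n$ large. All points in a cycle have the same degree. Put $u=\log\|g'\|$ and
$$c_n(j)=\langle\varphi(x)\,u(g^jy)\rangle_{(x_n,y_n)},\qquad j\in\mathbb Z/n.$$
The quantity in the proposition is $\sum_jc_n(j)$. Put $u_t=\max(u,-t)$, so that $\|u_t\|_{\rm Lip}\ll e^t$, and put $t_n=\lfloor\varepsilon n/40\rfloor$. Implied constants are independent of $n,j,t$.

**Step 1: truncation.** We claim that for some $0<a\le1$,
$$\langle u_t-u\rangle_{g^jy_n}\ll e^{-at}\qquad(1\le t\le t_n).\tag{3.1}$$
By (Q3) we can choose $a\le1$ with $\int(u_t-u)\,d\mu_g\ll e^{-2at}$. Corollary 2.2 gives
$$\langle u_t-u_{t_n+1}\rangle_{g^jy_n}\ll e^{-2at}+e^{t_n-\varepsilon n/4}\ll e^{-2at}.$$

Every conjugate of $y_n$ is repelling, by (Q3). Since $u$ is bounded above, it follows that $u\ge-O(n)$ on their cycles. On these cycles we therefore have $u_{t_n}-u\ll n(u_{t_n}-u_{t_n+1})$. The average of the right side is $\ll ne^{-2at_n}\ll e^{-at_n}$. This proves (3.1).

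**Step 2: a gap principle.** Put $\kappa=\varepsilon/(2\log d)$. Let $Z$ be a curve over $K$ of degree at most $D$, where $2D^2\le e^{\varepsilon n/2}$. We claim that for $k\geq 0$,
$$(x_n,g^jy_n),\ (x_n,g^{j+k}y_n)\in Z\quad\Longrightarrow\quad d^k\le D^2\ \text{ or }\ k\ge\kappa n.\tag{3.2}$$
Both coordinates have more than $D$ conjugates, so we may discard the vertical and horizontal components of $Z$. On each remaining component, the degree of the second projection divided by that of the first lies in $[1/D,D]$. Applying ${\rm id}\times g^k$ multiplies this ratio by $d^k$.

So if $d^k>D^2$, the curves $Z$ and $({\rm id}\times g^k)^{-1}Z$ have no common component. By Bézout they meet in at most $2d^kD^2$ points. The intersection contains the Galois orbit of $(x_n,g^jy_n)$. Thus $2d^kD^2\ge e^{\varepsilon n}$, which gives $k\geq\kappa n$.

**Step 3: uniform summability.** For each integer $t\ge1$, apply Lemma 2.1 to $\varphi(x)u_t(y)$, which has integral zero, with $\eta=e^{-2t}$. Taking unions, we obtain increasing curves $Z_t$ of degree $O(e^{8t})$, independent of $n$. Put
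$$J_n(t)=\{j\in\mathbb Z/n:(x_n,g^jy_n)\in Z_t\}.$$
For $t\le t_n$, (3.1) gives $|c_n(j)|\ll e^{-at}$ when $j\notin J_n(t)$. By (3.2), every interval of length less than $\kappa n$ contains $O(t)$ elements of $J_n(t)$. So $|J_n(t)|\ll t$. For fixed $s$ it follows that
$$\sum_{j\notin J_n(s)}|c_n(j)|\ll\sum_{t\ge s}(t+1)e^{-at}+ne^{-at_n}.\tag{3.3}$$

**Step 4: clusters.** Call a sequence $(j_n)$ *algebraic* if the points $(x_n,g^{j_n}y_n)$ lie on one irreducible curve over $\overline{\mathbb Q}$. Suppose the distance in $\mathbb Z/n$ between two algebraic sequences tends to infinity. By (3.2), applied to the union of the conjugates of the two curves, that distance is eventually at least $\kappa n$.

Hence there is a largest $q\ge0$ such that, along some subsequence, there are $q$ algebraic sequences $j_n^1,\dots,j_n^q$ whose pairwise distances tend to infinity. Pass to this subsequence. The corresponding curves are neither vertical nor horizontal, and they are periodic by (Q5). If $g=f$ and $y_n=x_n$, the diagonal shows that $q\ge1$.

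By maximality, for fixed $s$ the set $J_n(s)$ stays within bounded distance of $\{j_n^1,\dots,j_n^q\}$. It is eventually empty if $q=0$. So (3.3) gives
$$\lim_{R\to\infty}\limsup_n\Big|\sum_jc_n(j)-\sum_{i=1}^q\sum_{k=-R}^{R-1}c_n(j_n^i+k)\Big|=0.\tag{3.4}$$

**Step 5: each cluster contributes $\beta$.** Let $(j_n)$ be one of these sequences. Let $C$ be its curve, with $p,B,\pi_1,\pi_2$ as in (1.2). We show that
$$\lim_{R\to\infty,\ p\mid R}\ \lim_n\sum_{k=-R}^{R-1}c_n(j_n+k)=\beta.\tag{3.5}$$

We may assume that $B,\pi_1,\pi_2$ are defined over $K$. Indeed, they are defined over a finite Galois extension $K'$. An average over $K$ is the mean of $[K':K]$ averages over $K'$, taken at conjugate points. The conjugate sequences are again large and lie on conjugate curves.

Write $R=pr$. The point $(f^{-R}x_n,g^{j_n-R}y_n)$, with negative iterates taken along the cycles, lies on $C$. For large $n$ it has a unique preimage in the normalization. This preimage is $B$-periodic and its degree tends to infinity. By Corollary 2.2, its Galois orbit equidistributes to $\mu_B$.

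Estimate (3.1) lets us pass from $u_t$ to $u$. Thus the inner limit in (3.5) is
$$\int(\varphi\circ\pi_1B^r)\cdot\big(\log\|(g^{2R})'\|\circ\pi_2\big)\,d\mu_B.$$
Put $w=\log\|\pi_2'\|-\log\|\pi_1'\|\in L^2(\mu_B)$. The chain rule gives
$$\log\|(g^{2R})'\|\circ\pi_2=\log\|(f^{2R})'\|\circ\pi_1+w\circ B^{2r}-w.$$
The first term contributes the integral in Lemma 3.1. The contributions of the other two tend to zero, since $\mu_B$ is mixing and $\varphi\circ\pi_1$ has mean zero. This proves (3.5), and (3.4) completes the proof. ∎

To treat multipliers and lengths together, consider quadruples $(f_1,f_2,g_1,g_2)$ of maps of degree $d$. A *matching at level $n$* is a list of quadruples $(x_1,x_2,y_1,y_2)$ of fixed points of their $n$-th iterates such that
$$\lambda_n(x_1)\lambda_n(x_2)=\lambda_n(y_1)\lambda_n(y_2).\tag{3.6}$$
In each coordinate, a fixed point may be used at most as often as its multiplicity. Common elements of $S_n(f)$ and $S_n(g)$ give a matching for $(f,f,g,g)$. Common elements of $L_n(f)$ and $L_n(g)$ give one for $(f,\bar f,g,\bar g)$.

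**Proposition 3.3.** *Suppose the four maps are defined over $\overline{\mathbb Q}$ and $f_1$ is non-exceptional. Let $\varepsilon>0$ and let $n$ be large. In any matching at level $n$, all but fewer than $e^{\varepsilon n}$ quadruples have the following property: for some $i\in\{1,2\}$ and $j\geq0$, the point $(x_1,g_i^jy_i)$ lies on a periodic curve for $(f_1,g_i)$ over $\overline{\mathbb Q}$.*

*Proof.* By Corollary 2.2 and (Q3), if $\varepsilon'>0$ is small then fewer than $e^{\varepsilon n}$ quadruples have a coordinate of degree less than $e^{\varepsilon'n}$. Suppose one of the remaining quadruples lacks the property for infinitely many $n$. This gives four large sequences.

Relation (3.6) holds for all Galois conjugates. Take logarithms of moduli, multiply by $\varphi(x_1)$ with $\varphi$ chosen for $f_1$, and average. Four applications of Proposition 3.2 give, along a subsequence,
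$$(q_1+q_2)\beta=(q_3+q_4)\beta.$$
Here $q_1\ge1$, $q_2\ge0$ and $q_3=q_4=0$. This contradicts $\beta\ne0$. ∎

## 4. The group of an intertwining class

In this section maps and curves are defined over $\mathbf k=\overline{\mathbb Q}$ or $\mathbb C$. We recast Pakovich's theory of semiconjugacies [P3] in the language of difference fields, used by Medvedev and Scanlon [MS]. Part (a) below is a uniform counterpart of results of Beaumont and Pakovich discussed in [P4].

**Proposition 4.1.** *Let $f$ be non-exceptional of degree $d$. There is a group $\Gamma$ with a homomorphism $\deg:\Gamma\to\mathbb Q_{>0}$, and a degree-preserving identification of $\Gamma^+=\{\deg\ge1\}$ with a monoid of rational maps, such that:*

*(a) The kernel $T$ of $\deg$ has order at most $\max(60,2d)$, and $\Gamma/T\cong\mathbb Z$. For some $m=m(d)\geq1$, elements of equal degree have equal $m$-th powers, and these powers are central.*

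*(b) Every $g$ intertwined with $f$ is equivalent to a quotient $B_g/H_g$, where $H_g\le T$ and $B_g\in\Gamma$ has degree $d$. Up to isomorphism, $H_g$ is the largest group $H$ for which $g$ is equivalent to some quotient $B/H$.*

*(c) For two such maps $g,g'$, every periodic curve for $(B_g/H_g,\ B_{g'}/H_{g'})$ is the image of $(\theta U,\theta'V)$ for some $U,V\in\Gamma^+$. Here $\theta,\theta'$ are the quotient maps.*

*(d) Let $B\in\Gamma$ have degree $d$ and normalize $H\le T$. If $(H',B')$ is conjugate to $(H,B)$ in $\Gamma$, then $B'/H'\sim B/H$.*

*Proof.* We use the following elementary fact. If $b$ normalizes a finite group $H$ and $m$ is a multiple of $|H|\,|{\rm Aut}\,H|$, then
$$(hb)^m=b^m\quad\text{for all }h\in H.\tag{4.1}$$

**Models.** Let $b$ be a $\mathbf k$-automorphism of a field $\Omega\supset\mathbf k$. A *model* of $(\Omega,b)$ is a rational subfield $E=\mathbf k(z)$ with $bE\subset E$ and $\bigcup_ib^{-i}E=\Omega$. It defines a rational map $B$ by $b(z)=B(z)$. If a model exists, Lüroth's theorem shows that every finitely generated subfield other than $\mathbf k$ is rational.

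Every $f$ arises in this way. Take $\Omega_f=\mathbf k(x_i:i\in\mathbb Z)$, where $x_0$ is transcendental and $x_{i+1}=f(x_i)$, with the automorphism $\sigma_f(x_i)=x_{i+1}$.

*Two maps are equivalent if and only if they come from models of the same $(\Omega,b)$.* Indeed, if $B=VU$, then $\mathbf k(U(z))$ is a model giving $UV$. Conversely, let $E,E'$ be models and let $E_i$ be the compositum of $E$ and $b^iE'$. Then $bE_i\subset E_{i+1}\subset E_i$, so consecutive models differ by an elementary transformation. Finally $E_i=E$ for $i\gg0$ and $E_i=b^iE'$ for $i\ll0$.

**Finite symmetry groups.** Suppose $(\Omega,b)$ has a model $E$ giving a non-exceptional map of degree $d$. Let $H$ be a finite group of $\mathbf k$-automorphisms normalized by $b$. The compositum $E'$ of the fields $hE$ is an $H$-stable model. The action of $H$ on $E'$ is faithful, because $H$ commutes with a power of $b$. So $H$ is a Möbius group normalized by the map $B$ of $E'$. The field $(E')^H$ is a model of $(\Omega^H,b)$ giving $B/H$.

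We claim that
$$|H|\le\max(60,2d).\tag{4.2}$$
If $|H|>60$, then $H$ is cyclic or dihedral. It has a characteristic cyclic subgroup of order $N\ge|H|/2$, generated by $z\mapsto\zeta z$ in a suitable coordinate. Then $B(\zeta z)=\zeta^rB(z)$ for some $r$. As $B$ is not a monomial, it has at least $N$ zeros or at least $N$ poles in $\mathbf k^*$. So $N\le d$.

**A maximal extension.** Extend $\sigma_f$ to an automorphism $b$ of an algebraic closure of $\Omega_f$. Let $L=\Omega_f(\xi)$ be a finite Galois extension with $bL=L$. For $i\ll0$, the field $E=\mathbf k(x_i,\xi)$ satisfies $bE\subset E$ and $\bigcup_jb^{-j}E=L$.

The curve with function field $E$ carries an endomorphism of degree $d$ semiconjugate to $f$. By (Q1), the curve is rational and the endomorphism is non-exceptional. Now (4.2) bounds ${\rm Gal}(L/\Omega_f)$. Such extensions are closed under composita, so there is a largest one. Call it $\widetilde\Omega_f$, and write $b_f$ for the restriction of $b$.

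*The field $\widetilde\Omega_f$ contains every finite extension $L$ of $\Omega_f$ to which some $\sigma_f^p$, $p\geq1$, extends as an automorphism.* Indeed, the Galois closure $L'$ is stable under every extension of $\sigma_f^p$, and so under $b^p$. The compositum of $L',bL',\dots,b^{p-1}L'$ is then Galois and $b$-stable.

**Periodic curves.** Let $C$ be a periodic curve for $(f,g)$, with data (1.2). The maps $\pi_1,\pi_2$ embed $\Omega_f,\Omega_g$ in $\Omega_B$, with index at most $\deg\pi_1,\deg\pi_2$ respectively. The automorphism $\sigma_B$ restricts to $\sigma_f^p$ and $\sigma_g^p$.

Extend $\sigma_B$ to an automorphism $s$ of an algebraic closure. The compositum of $\Omega_B$, $\widetilde\Omega_f$ and $\widetilde\Omega_g$ is $s$-stable and finite over both $\Omega_f$ and $\Omega_g$. It therefore equals both $\widetilde\Omega_f$ and $\widetilde\Omega_g$. By (4.1), the automorphisms $s,b_f^p,b_g^p$ of this field have a common power.

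Thus $C$ gives an isomorphism $\gamma_C:\widetilde\Omega_g\to\widetilde\Omega_f$ carrying $b_g^n$ to $b_f^n$ for some $n\ge1$. If $y_0\in\Omega_g$ is the generator analogous to $x_0$, then $(x_0,\gamma_Cy_0)$ is a generic point of $C$.

**The group.** Put $(\Omega,b)=(\widetilde\Omega_f,b_f)$, and choose a model $E_0$ with map $B_0$. Let $\Gamma_n$ be the centralizer of $b^n$ in ${\rm Aut}_{\mathbf k}\,\Omega$, and let $\Gamma=\bigcup_{n\geq1}\Gamma_n$.

If $\gamma\in\Gamma_n$, then $\gamma b^{nj}$ maps $E_0$ into itself for large $j$. It is determined by the resulting rational map, which commutes with $B_0^n$. Define $\deg\gamma$ to be the degree of that map divided by $d^{nj}$. This is a homomorphism.

By (Q6), $\langle b^n\rangle$ has finite index in $\Gamma_n$. So $T\cap\Gamma_n$ is finite. It is normalized by $b$, so it satisfies (4.2), and so does the directed union $T$. Now (4.1) gives the assertion on $m$-th powers in (a). These powers are central because conjugate elements have equal degree. Hence $\Gamma=\Gamma_m$, and $\Gamma/T$ is infinite cyclic.

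Let $E$ be the compositum of the fields $\gamma E_0$ with $\gamma\in\Gamma^+$. The finitely many $\gamma$ with $1\le\deg\gamma<d$ suffice, so $E=\mathbf k(z)$. This field is stable under $\Gamma^+$ and is a model for every element of degree $d$. The assignment $\gamma\mapsto\gamma(z)$ embeds $\Gamma^+$ in the rational maps, reversing products. We pass to the opposite group to correct this. The embedding preserves degrees, since every element has a positive power in $\langle b\rangle$.

For $g$ intertwined with $f$, use one periodic curve to identify $\widetilde\Omega_g$ with $\Omega$. Put $B_g=b_g$ and $H_g={\rm Gal}(\Omega/\Omega_g)$. Then $B_g\in\Gamma$, $H_g\le T$, and $E^{H_g}$ is a model of $\Omega_g$. So $g\sim B_g/H_g$. If also $g\sim B/H$, then $\Omega_B$ is a Galois extension of $\Omega_g$ with group $H$, to which $\sigma_g$ extends. Thus $H$ is a quotient of $H_g$. This proves (b).

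For (c), apply the description of periodic curves to the two quotients. A periodic curve has a generic point $(\theta(z),\theta'(\gamma z))$ with $\gamma\in\Gamma$. Apply a large power of the field automorphism $b$ to both coordinates.

For (d), the conjugating element is an isomorphism $(\Omega^H,B)\cong(\Omega^{H'},B')$. ∎

**Corollary 4.2.**

1. *Equivalence and intertwining are constructible relations, defined over $\mathbb Q$, on non-exceptional maps of degree $d$. Each such map is intertwined with finitely many conjugacy classes.*
2. *If $d$ is even or $f$ is a polynomial, then $T$ contains no Klein four-group.*
3. *For $f$ outside a proper closed subset of $M_d$ defined over $\mathbb Q$, every map intertwined with $f$ is conjugate to $f$.*

*Proof.* (1) By (Q2), equivalent maps are joined by a chain of bounded length. So equivalence is constructible, and equivalent maps are semiconjugate by maps of bounded degree. If $f,g$ are intertwined, put $R=B_f^m=B_g^m$. Then $f^mX=XR$ and $g^mY=YR$, with $\deg X$ and $\deg Y$ bounded in terms of $d$. Conversely, such equations give a periodic curve. Finiteness holds because there are finitely many possible pairs $(H_g,B_g)$.

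(2) Lifts to ${\rm GL}_2$ of two generators of a Klein four-group have commutator $-1$. If $T$ contains such a group, the relations $B_ft=\alpha(t)B_f$ force a homogeneous lift of $B_f$ to be odd. So $d$ is odd.

If $f$ is a polynomial, choose $X$ with $fX=XB_f$. Then $X^{-1}(\infty)$ is a finite totally invariant set of $B_f$. Since $B_f$ is not a power map, the largest finite totally invariant set of $B_f^m$ is a single point. The group $T$ commutes with $B_f^m$, so it fixes this point and is cyclic.

(3) Exceptional maps lie in a proper closed subset. If $T=1$, every map intertwined with $f$ is equivalent to $f$. It is then conjugate to $f$ unless $f$ is decomposable. Compositions of maps of degrees $a,b\geq2$ depend on $2a+2b-1<2ab+1$ parameters, so they lie in a proper closed subset.

Suppose $T\ne1$. By (1), it suffices to show that the possible maps $B=B_f$ lie in a subset of $M_d$ of dimension less than $2d-2$. There are finitely many $T$ up to conjugacy. Fix nontrivial $t,t'\in T$ with $Bt=t'B$. Choose source and target coordinates diagonalizing $t$ and $t'$. The numerator and denominator of $B$ then involve disjoint sets of monomials, so $B$ depends on at most $d$ parameters.

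This suffices if $d\ge3$. If $d=2$, then by (2) we can choose $t$ in a characteristic cyclic subgroup of $T$. One coordinate then serves for both $t$ and $t'$, and conjugation by scalings removes a parameter. Finally, the set of $f$ for which the conclusion fails is defined over $\mathbb Q$, by (1). ∎

**Proof of Theorems A and C(1).** Fix $\varepsilon>0$ and an infinite set $\mathcal N$ of positive integers. The existence of a matching of given size and level is a Zariski closed condition over $\mathbb Q$. Indeed, the space of orderings of the multipliers is finite over the space of maps. So the quadruples having a matching of size at least $e^{\varepsilon n}$ at every level $n\in\mathcal N$ form a closed set over $\mathbb Q$.

Consider those for which $f_1$ is non-exceptional and is intertwined with neither $g_1$ nor $g_2$. They form a constructible set over $\mathbb Q$. It has no $\overline{\mathbb Q}$-points by Proposition 3.3, so it is empty. Applying this to $(f,f,g,g)$ and $(f,\bar f,g,\bar g)$ proves Theorem A. Theorem C(1) follows from Corollary 4.2(3). ∎

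## 5. Sunada pairs

We write unions of multisets additively.

**Lemma 5.1.** *Let $B$ normalize $H$, with quotient map $\theta$. Consider the multisets*
$$|H|\cdot S_n(B/H)\qquad\text{and}\qquad\sum_{h\in H}S_1(hB^n).$$
*Delete from the first the entries at critical values of $\theta$, and from the second the entries at critical points of $\theta$. The remaining multisets are equal. If all entries deleted from the second are zero, the original multisets are equal.*

*Proof.* Let $x$ be fixed by $(B/H)^n$ and not be a critical value of $\theta$. Each of its $|H|$ preimages is fixed by exactly one $hB^n$, and $\theta$ conjugates the germs. This proves the first assertion.

At a fixed critical value of $\theta$, the multiplier is a positive power of a multiplier upstairs. So under the last hypothesis all deleted entries are zero. The two multisets have the same size, and are therefore equal. ∎

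**Proposition 5.2.** *Every Sunada pair $(f,g)$ is isospectral. Moreover $f^2=g^2$ in types I and III, and $f^3=g^3$ in type II.*

*Proof.* In type I, $(\iota B)^2=B^2$. The critical points $\pm1$ of $\theta$ are critical for $B$. So for odd $n$, Lemma 5.1 and (Q2) give
$$2S_n(f)=S_n(B)+S_n(\tau B)=S_n(\iota B)+S_n(\iota\tau B)=2S_n(g).$$

In the other two types write $f=B_1/H$ and $g=B_2/H$. An element of $IB^n$ is determined by the automorphism it induces on $I$, which is an element of ${\rm Aut}\,A_5=S_5$.

In type II, $B_1^3=B_2^3$. For $3\nmid n$, all elements of $HB_1^n\cup HB_2^n$ induce 3-cycles.

In type III, the normalizer of $H$ in $S_5$ has order 20. Its quotient by $H$ is cyclic of order 4, and $B_1,B_2$ give the two generators. So $HB_1^2=HB_2^2$. For odd $n$, all elements of $HB_1^n\cup HB_2^n$ induce 4-cycles.

All 3-cycles are conjugate under $A_5$, and so are all 4-cycles. Hence, for these $n$, all the maps $\gamma\in HB_1^n\cup HB_2^n$ are conjugate by elements of $I$. Also, the automorphism $\alpha$ induced by such a $\gamma$ fixes no nontrivial element of $H$.

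Suppose $\gamma$ and some $1\ne h\in H$ fix a point $z$. If $\gamma'(z)\ne0$, then $h$ and $\alpha(h)$ fix $z$ with the same derivative. They lie in a finite group, so they are equal, a contradiction. Hence $\gamma'(z)=0$, and Lemma 5.1 gives $S_n(f)=S_1(\gamma)=S_n(g)$. ∎

**Lemma 5.3.** *Suppose $B$ satisfies the conditions of type I, except possibly $B'(1)=0$. If $S_1(B/H)=S_1(\iota B/H)$, then $B'(1)=0$.*

*Proof.* The map $B$ permutes $\{\pm1\}$. Exchanging $B$ and $\iota B$ if necessary, assume that $B$ fixes $\pm1$, with multiplier $\nu$. Then $\iota B$ and $\iota\tau B$ fix neither point, so
$$2S_1(B/H)=2S_1(\iota B/H)=S_1(B)+S_1(\tau B).$$
Thus the entries deleted in Lemma 5.1 for $B$ agree. On the left they all equal $\nu^2$. On the right they include $\nu$ and $-\nu$. Hence $\nu=0$. ∎

**Example 5.4 (degree 7).** Let $\zeta=e^{2\pi i/5}$ and $a=(\sqrt5-1)/2$. Klein's icosahedral group is generated by
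$$r(z)=\zeta z,\qquad\tau(z)=-1/z,\qquad s(z)=\frac{a-z}{1+az}.$$
Direct substitution shows that $B(z)=z^2(z^5-7)/(7z^5+1)$ satisfies
$$Br=r^2B,\qquad B\tau=\tau B,\qquad Bs=\tau sB.$$
The induced automorphism is outer, since $r$ and $r^2$ are not conjugate Möbius transformations. With $H=\langle r\rangle$ and $w=z^5$, the resulting pair of type III is (1.1).

Both maps have superattracting cycles, so they are not Lattès. For both, the points of local degree 5 are exactly $7$ and $-1/7$, and their images form the set $\{0,\infty\}$. The map $f$ fixes $0$ and $\infty$, while $g$ swaps them. So $f$ and $g$ are not conjugate. Since 7 is prime, they are not equivalent.

**Example 5.5 (equal lengths, different multipliers).** For $a\neq\pm1$ let
$$B(z)=z^3\,\frac{z^8+a}{1+az^8},\qquad \nu=B'(1)=\frac{11-5a}{1+a}.$$
This map commutes with $\iota(z)=-z$ and $\tau(z)=1/z$. Multiplication by $i$ conjugates $B$ to $\iota B$. Multiplication by a primitive eighth root of unity conjugates $\tau B$ to $\iota\tau B$. Put $f_\nu=B/\langle\tau\rangle$ and $g_\nu=\iota B/\langle\tau\rangle$. Both have a superattracting fixed point, and their even iterates agree.

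Take $\nu$ transcendental with $|\nu|=1$. For odd $n$, Lemma 5.1 shows that $2S_n(f_\nu)$ is obtained from $2S_n(g_\nu)$ by replacing $\nu^n,\nu^n,-\nu^n,-\nu^n$ with four copies of $\nu^{2n}$. So the length spectra agree and the multiplier spectra do not.

Finally, $\bar g_\nu=g_{1/\nu}$. If $S_1(f_\nu)=S_1(g_{1/\nu})$, this algebraic identity over $\mathbb Q$ would persist at $\nu=1$, contradicting Lemma 5.3. This disproves Conjecture 1.10 of [JX2].

## 6. The classification

### Frobenius classes

Keep the notation of Proposition 4.1. Call $z\in\mathbb P^1$ *free* if its stabilizer in $T$ is trivial. All but finitely many points are free. A free point is fixed by at most one element of $\Gamma^+$ of any given degree. If $W\in\Gamma^+$ and $W(z)$ is free, then $z$ is free.

It follows that, for $n\ge1$:

$(*)$ If $z$ is free and fixed by $\gamma\in\Gamma$ of degree $d^n$, and $W\in\Gamma^+$, then $W(z)$ is free and fixed by $W\gamma W^{-1}$.

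Indeed, for large $j$ the element $\gamma^jW^{-1}\in\Gamma^+$ sends $W(z)$ to $z$.

Let $B/H$ be one of the quotients in Proposition 4.1(b). Suppose $x=\theta(z)$ is fixed by $(B/H)^n$ and $z$ is free. A unique element of $HB^n$ fixes $z$. Its conjugacy class in $\Gamma$ depends only on $x$ and $n$, and we denote it by ${\rm Fr}_n(x)$.

**Lemma 6.1.**

1. *For a conjugacy class $\mathfrak c$, the number of $x$ with ${\rm Fr}_n(x)=\mathfrak c$ is $d^n|\mathfrak c\cap HB^n|/|H|+O(1)$.*
2. *Let $f_0,g_0$ be two such quotients, and let $x,y$ be fixed points of $f_0^n,g_0^n$ whose classes are defined. If $(x,g_0^jy)$ lies on a periodic curve, then ${\rm Fr}_n(x)={\rm Fr}_n(y)$.*

*Proof.* Each $\gamma\in HB^n$ satisfies $\gamma^m=B^{nm}$. By (Q3) for $B$, it has $d^n+O(1)$ distinct free fixed points. Each $x$ has $|H|$ preimages. This gives (1).

For (2), write $(x,g_0^jy)=(\theta U(z),\theta'V(z))$. Then $U(z)$ is free and fixed by an element of ${\rm Fr}_n(x)$. By $(*)$, the point $V(z)$ is free and fixed by an element of ${\rm Fr}_n(y)$. Choose $W\in\Gamma$ with $WU^{-1},WV^{-1}\in\Gamma^+$. By $(*)$, the point $W(z)$ is free and is fixed by an element of each class. These two elements coincide. ∎

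### Exceptional maps

Suppose $f,g$ have the same length spectrum. By Theorem A and (Q1), either both are exceptional or neither is.

The numbers of zeros in $(L_1,L_2)$ are $(0,0)$ for Lattès maps, $(2,2)$ for $z^d$, $(0,2)$ for $z^{-d}$, and $(1,1)$ for $\pm$ the Chebyshev polynomial. The two Chebyshev signs give conjugate maps when $d$ is even. When $d$ is odd, only the plus sign has $d^2\in L_1$. So Theorems B and C(2) hold for exceptional maps. From now on all maps are non-exceptional.

### Proof of Theorem B

Sufficiency follows from (Q2) and Proposition 5.2. For necessity, the hypotheses and conclusions are constructible over $\overline{\mathbb Q}$, by Corollary 4.2(1). We may therefore assume that $f,g$ are defined over $\overline{\mathbb Q}$.

They are intertwined by Theorem A. Replace them by equivalent quotients $B_1/H_1$ and $B_2/H_2$ as in Proposition 4.1.

Choose a multiplier-preserving bijection between the fixed points of $f^n$ and $g^n$, counted with multiplicity. By Proposition 3.3 and Lemma 6.1(2), it preserves ${\rm Fr}_n$ with $o(d^n)$ exceptions. Apply Lemma 6.1(1). The ratios occurring there have bounded denominators, so for large $n$ and every class $\mathfrak c$,
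$$\frac{|\mathfrak c\cap H_1B_1^n|}{|H_1|}=\frac{|\mathfrak c\cap H_2B_2^n|}{|H_2|}.$$
Multiplying by powers of the central element $B_1^m=B_2^m$ extends this to all $n\in\mathbb Z$. The case $n=0$, $\mathfrak c=\{1\}$ gives $|H_1|=|H_2|$. Hence, for every $\mathfrak c$,
$$|\mathfrak c\cap H_1|=|\mathfrak c\cap H_2|,\qquad|\mathfrak c\cap H_1B_1|=|\mathfrak c\cap H_2B_2|.\tag{6.1}$$

The quotient $B_i/H_i$ depends only on the coset $H_iB_i$. By Proposition 4.1(d), we may conjugate either pair $(H_i,B_i)$. If this makes the subgroups and the cosets equal, then $f\sim g$. We go through the finite Möbius groups $T$.

**Case 1: $H_1$ is normal in $\Gamma$.** By (6.1), $H_2=H_1$ and $B_1$ is conjugate to an element of $H_2B_2$. So $f\sim g$. This covers cyclic $T$. In the other cases we assume that $H_1$ is not normal.

**Case 2: $T$ is a Klein four-group.** By (6.1) we may assume that $H_1=H_2=H$, of order 2. Choose $A\in\Gamma$ generating $\Gamma/T$, and $k$ with $A^k\in TB_1$. The element $A^k$ normalizes $H$ and acts trivially on $T/H$. So its conjugacy class $\{tA^kt^{-1}:t\in T\}$ lies in $HA^k$.

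If $HB_1\ne HB_2$, these two cosets partition $TB_1$, and the class meets exactly one of them. This contradicts (6.1). So $f\sim g$.

**Case 3: $T$ is dihedral of order at least 6.** Its cyclic rotation subgroup is normal in $\Gamma$. By (6.1), $H_1$ and $H_2$ meet it in the same subgroup $H_0$, which is also normal in $\Gamma$.

Pass to $\Gamma/H_0$, acting on $\mathbb P^1/H_0$. This leaves $f,g$ unchanged and preserves (6.1) and Proposition 4.1(d). Unless we are now in Case 1 or 2, the rotation subgroup has order $N\ge3$ and each $H_i$ is generated by a reflection. After conjugating and choosing a coordinate, the rotations are $z\mapsto\zeta z$ with $\zeta^N=1$, and $H_1=H_2=H=\langle\tau\rangle$ with $\tau(z)=1/z$.

The element $B_2B_1^{-1}\in T$ centralizes $\tau$. So if $HB_1\ne HB_2$, then $N$ is even and $HB_2=H\iota B$, where $B=B_1$ and $\iota(z)=-z$. The element $\iota$ is central in $\Gamma$.

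Conjugate elements of $\Gamma$ induce the same automorphism of the rotation subgroup, because its automorphism group is abelian. The elements $B$ and $\tau B$ induce different automorphisms, because $N\ge3$. So (6.1) forces $B$ to be conjugate to $\iota B$, and $\tau B$ to $\iota\tau B$. By Proposition 4.1(d), $B\sim\iota B$ and $\tau B\sim\iota\tau B$. Lemma 5.3 gives $B'(1)=0$. This is type I.

**Case 4: $T$ is $A_4$, $S_4$ or $A_5$.** Conjugation gives a homomorphism $\rho:\Gamma\to{\rm Aut}\,T$, whose target is $S_4$, $S_4$ or $S_5$ respectively. It is injective on each coset of $T$. In these three groups, subgroups with the same number of elements of each cycle type are conjugate. So we may assume $H_1=H_2=H$.

Suppose $HB_1\ne HB_2$. Their images are distinct cosets of $H$ in its normalizer $N(H)\le{\rm Aut}\,T$. By (6.1), they have the same cycle types. So neither contains the identity, and $[N(H):H]\ge3$. As $H$ is not normal, this leaves the following possibilities.

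| $H$ | $N(H)$ | Nontrivial cosets of $H$ in $N(H)$ |
|---|---|---|
| $\langle(12)(34)\rangle$ | dihedral of order 8 | one each of transpositions, double transpositions and 4-cycles |
| order 3 in $A_5$ | $S_3\times S_2$ | one of transpositions, one of double transpositions, one containing elements of order 6 |
| Klein four-group in $A_5$ | $S_4$ | three odd cosets, conjugate under $A_4$; two cosets of 3-cycles |
| order 5 in $A_5$ | order 20 | one of double transpositions; two of 4-cycles |

In the first two rows the cosets are distinguished by cycle types, so these rows do not occur.

In the third row, two odd cosets are conjugate under $T$, and then $f\sim g$. Otherwise $\rho(B_1)=\omega\in T$ has order 3. Then $B=\omega^{-1}B_1$ centralizes $T$, and $HB_2=H\omega^{-1}B$. This is type II.

In the fourth row, $B_1$ induces an outer automorphism, and $HB_2=H\tau B_1$ for an involution $\tau\in T$ normalizing $H$. This is type III.

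This proves the classification. The statement about second and third iterates follows from Proposition 5.2. If $d$ is even or $f$ is a polynomial, Corollary 4.2(2) shows that $T$ is cyclic or dihedral of order $2N$ with $N$ odd. Cases 1 and 3 then give $f\sim g$. ∎

### Proof of Theorem C(2)

The quadruple $(f_1,f_2,g_1,g_2)=(f,\bar f,g,\bar g)$ has the following properties:

- all four maps are non-exceptional;
- there is a matching of size $d^n+1$ at every level $n$;
- $H_{f_1}\cong H_{f_2}$ and $H_{g_1}\cong H_{g_2}$;
- $d$ is even or $f_1$ is a polynomial.

We show that every such quadruple satisfies $f_1\sim g_1$ or $f_1\sim g_2$. By the characterization in Proposition 4.1(b), the isomorphism type of $H_g$ is a constructible function of $g$. So we may again assume that the four maps are defined over $\overline{\mathbb Q}$.

Let $\Gamma$ be the group of $f_1$. Replace $f_1$, and each $g_i$ intertwined with it, by the corresponding quotient. By Proposition 3.3 and Lemma 6.1, every conjugacy class meeting $H_{f_1}B_{f_1}^n$ also meets $H_{g_i}B_{g_i}^n$ for one of these $g_i$. As before, this holds first for large $n$ and then for all $n$.

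Take $n=0$. Every element order occurring in $H_{f_1}$ occurs in $H_{g_1}\cong H_{g_2}$. The argument so far is symmetric in the two pairs, so these groups have the same set of element orders.

Take $n=1$. After conjugating and changing a coset representative, we have $B_{f_1}=B_{g_i}=B$ for some $i$.

The group $T$ is cyclic or dihedral of order $2N$ with $N$ odd. In such a group, two subgroups with the same set of element orders are either equal, or conjugate and self-normalizing. If $H_{f_1}=H_{g_i}$, we are done.

Otherwise write $H_{g_i}=tH_{f_1}t^{-1}$ with $t\in T$. The elements $tBt^{-1}$ and $B$ have the same degree and both normalize $H_{g_i}$. They therefore lie in the same coset of $H_{g_i}$. Proposition 4.1(d) gives $f_1\sim g_i$. ∎
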